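\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ball}{\mathsf{B}}
\newcommand{\dist}{\mathsf{dist}}
\newcommand{\buy}{\mathsf{Buy}}
\newcommand{\connect}{\mathsf{Connect}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pset}{\mathcal{P}}
\newcommand{\lset}{\mathcal{L}}
\newcommand{\fset}{\mathcal{F}}

\title{Sublinear Additive Spanners at and below the Thorup--Zwick Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A subgraph $H$ of an undirected unweighted $n$-vertex graph $G$ is a \emph{spanner} with stretch function $f$ if $\dist_H(x,y)\le f(\dist_G(x,y))$ for all vertices $x,y$. Let $k\ge2$ be an integer and $\nu=1/(2^{k+1}-1)$. For the sublinear additive stretch $d+O(d^{1-1/k})$, the sparsest known spanners have $O(n^{1+(1+\delta)\nu})$ edges, where $\delta>0$ and the constant in the stretch is $2^{O(k^22^k/\delta)}$ [Tan and Zhang, 2023].

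Our first result is a spanner with $O(n^{1+\nu})$ edges and stretch $d+O(kd^{1-1/k})+2^{O(k)}$, where all hidden constants are absolute. Spanners therefore attain the trade-off of the emulators of [Thorup and Zwick, 2006] for every $k$, down to linear size.

Our second result is that $n^{1+\nu}$ is not the true bound: for every fixed $k\ge 2$, stretch of the same form is possible with $o(n^{1+\nu})$ edges. Hence the $n^{-o(1)}$ factor in the lower bound of [Abboud, Bodwin, and Pettie, 2017] cannot be removed. We bound this factor from above and below by powers of extremal densities of Ruzsa--Szemer\'edi type.
\end{abstract}

\tableofcontents
\newpage

\section{Introduction}

A spanner keeps few edges of a graph while roughly keeping its metric. Formally, let $G=(V,E)$ be an undirected unweighted graph on $n$ vertices. A subgraph $H\subseteq G$ has \emph{stretch function} $f$ if $\dist_H(x,y)\le f(\dist_G(x,y))$ for all $x,y\in V$. An \emph{emulator} meets the same requirement, but may be any weighted graph on $V$ that does not shorten distances. The basic question is how many edges a given $f$ requires.

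Multiplicative stretch $2\kappa-1$ is possible with $O(n^{1+1/\kappa})$ edges \cite{ADD}, and stretch $d+6$ with $O(n^{4/3})$ edges \cite{BKMP}. Below the exponent $4/3$, constant additive error is impossible \cite{AB}. One can instead ask for stretch $(1+\eps)d+\beta$, as Elkin and Peleg did \cite{EP}, or for the stronger \emph{sublinear additive} stretch $d+o(d)$. Throughout the paper, $k\ge2$ is an integer and
\[
\nu=\frac1{2^{k+1}-1}.
\]

Thorup and Zwick \cite{TZ} found emulators with stretch $d+O(kd^{1-1/k}+3^k)$ and $O(kn^{1+\nu})$ edges, and Huang and Pettie \cite{HP} reduced the size to $O(n^{1+\nu})$. Abboud, Bodwin, and Pettie \cite{ABP} proved that, for fixed $k$, stretch $d+O(d^{1-1/k})$ requires size $n^{1+\nu-o(1)}$ in any representation of the metric.

Spanners have lagged behind emulators. The constructions of \cite{TZ,Pettie,Chechik} are polynomially denser than $n^{1+\nu}$. The best previous bound is due to Tan and Zhang \cite{TanZhang}: for every constant $\delta>0$, they obtain $O(n^{1+(1+\delta)\nu})$ edges with stretch $d+2^{O(k^22^k/\delta)}d^{1-1/k}$. For any fixed constant in the stretch, this still exceeds the emulator bound by a polynomial factor. There is a gap even for a single value of $\eps$: the $(1+\eps,O(k/\eps)^{k-1})$-spanners of \cite{ABP,HP} have $O((k/\eps)^{h_k}n^{1+\nu})$ edges, with $0<h_k<3/4$. Abboud, Bodwin, and Pettie suggested that the size need not depend on $\eps$. Elkin and Neiman \cite{EN} asked for one spanner that has the additive term of \cite{EP} for all $\eps$ at once.

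\subsection{Our results}

\paragraph{Matching the emulator bound.} We remove $\delta$, and reduce the coefficient of $d^{1-1/k}$ from doubly exponential to linear in $k$. The parameter $k$ may depend on $n$.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that, for every integer $k\ge2$, every undirected unweighted graph on $n$ vertices has a spanner with at most $Cn^{1+\frac1{2^{k+1}-1}}$ edges and stretch function $f(d)=d+Ck\,d^{1-1/k}+C^k$.
\end{theorem}

Our constant $C$ is very large, and we have not tried to optimize it. The term $Ckd^{1-1/k}$ is at most $\eps d$ when $d\ge(Ck/\eps)^k$, and at most $Ck(Ck/\eps)^{k-1}$ otherwise. This gives the following.

\begin{corollary}
Every graph has a subgraph with $O(n^{1+\nu})$ edges that is a $(1+\eps,O(k/\eps)^{k-1})$-spanner for all $\eps\in(0,1]$ simultaneously. For $k=\lceil\log\log n\rceil$ it has $O(n)$ edges.
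\end{corollary}

For comparison, the $(1+\eps,O(\eps^{-1}\log\log n)^{\log\log n})$-spanner of \cite{Pettie} is built for a given $\eps$ and has $O(n\log\log(\eps^{-1}\log\log n))$ edges.

\paragraph{Going below it.} It is now natural to guess that the answer for fixed $k$ is $\Theta(n^{1+\nu})$. We show that this is false once the constant in the stretch is large enough. The saving is governed by the following extremal problem.

\begin{definition}
An \emph{$(\ell,N)$-system} is a graph with layers $0,\dots,\ell$ of $N$ vertices each and edges only between consecutive layers, together with a family of edge-disjoint \emph{designated} $\ell$-edge paths from layer $0$ to layer $\ell$. Each designated path must be the only $\ell$-edge path between its endpoints. Let $\theta_\ell(N)N^2$ be the largest possible number of designated paths, and let $\rho_\ell(n)=\sup_{N\ge n}\theta_\ell(N)$.
\end{definition}

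The case $\ell=2$ is the problem of Ruzsa and Szemer\'edi \cite{RS}. For fixed $\ell\ge2$ and large $n$ we have $2^{-O(\sqrt{\log n})}\le\rho_\ell(n)\le2^{-\Omega(\log^*n)}$; see Lemma~\ref{lem:systems}.

\begin{theorem}\label{thm:below}
For all $k,\ell\ge2$ there is $a=a(k,\ell)>0$ such that every $n$-vertex graph has a spanner with $O_{k,\ell}\big(n^{1+\nu}\rho_\ell(n)^{a}\big)$ edges and stretch $d+O((k+\ell)d^{1-1/k})+2^{O(k)}$. In particular, for every fixed $k\ge2$, stretch $d+O(kd^{1-1/k})+2^{O(k)}$ is possible with
\[
n^{1+\nu}/2^{\Omega(\log^*n)}=o\Big(n^{1+\frac1{2^{k+1}-1}}\Big)\quad\text{edges.}
\]
\end{theorem}

To our knowledge, $o(n^{1+\nu})$ was not known even for emulators. A converse follows by running the construction of \cite{ABP} on an arbitrary $(\ell,N)$-system.

\begin{theorem}\label{thm:lower}
For all $k\ge2$ and $C>0$ there are $\ell\ge2$ and $a'>0$ with the following property. For infinitely many $n$, there is an $n$-vertex graph whose spanners with stretch $d+Cd^{1-1/k}$ all have $\Omega_{k,C}\big(n^{1+\nu}\rho_\ell(n)^{a'}\big)$ edges.
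\end{theorem}

We do not determine the remaining subpolynomial factor. Theorems~\ref{thm:below} and~\ref{thm:lower} show that, up to constant powers and the choice of $\ell$, doing so amounts to estimating $\rho_\ell$.

\subsection{Technical overview}

\subsubsection{Path buying with nested potentials}

Tan and Zhang \cite{TanZhang} cover the graph by balls, send demand pairs to each ball, and recursively build a pairwise spanner inside it. Their parameter $\delta$ pays for the overlap of the balls and for grouping the balls by size. We keep their recursion on path segments and their ``bridge'' argument, which comes from Kavitha \cite{Kavitha}. We replace the cover by potential functions, in the spirit of the analyses of $+6$ spanners in \cite{BKMP,Knudsen}.

Call the set of vertices within distance $R$ of a shortest path its \emph{tube}. Suppose that we can ``buy'' any shortest path, meaning that all distances within its tube $T$ become well approximated, at amortized cost $|T|/\tau$. Give every vertex $\lambda$ credits, spread evenly over the vertices of a larger ball around it, say of size $U$. A share is released when the corresponding distance becomes well approximated.

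Now take a path inside such a ball, and consider a prefix and a suffix whose tubes have $M=U/(\lambda\tau)$ vertices. If some vertex near the middle is already well connected to both, then buying the prefix and the suffix suffices to connect the endpoints. Otherwise we buy the whole path. Every vertex near the middle then releases $M\lambda/U=1/\tau$ credits, which is exactly its share of the price. In both cases the amortized cost is $O(M/\tau)=O(U/(\lambda\tau^2))$.

This cost is again linear in a volume, so balls of different sizes need no separate treatment. Moreover, balls spaced along a single shortest path have constant overlap in every graph. We thus obtain a buying procedure for a larger radius, with $\tau$ replaced by $\Omega(\lambda\tau^2)$. This is the recurrence behind the emulators of \cite{TZ}.

\subsubsection{Summing over distance scales}

Treating each distance scale separately would seem to cost a logarithmic factor. However, repairing a large error takes many new edges, so at large scales we can afford a larger amortized cost per repair. The sizes then decay geometrically with the scale. The decay is slow, and the sum loses a factor $2^k$. We recover this factor at the bottom of the recursion, using distance preservers in balls of radius $t=2^{O(k)}$. This multiplies the coefficient of $d^{1-1/k}$ by only $t^{1/k}=O(1)$.

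\subsubsection{Saving more than a constant}

Because of the geometric decay, only short distances matter for Theorem~\ref{thm:below}. For these, the top level of the recursion can be replaced by paths between all pairs of about $n^{(1+\nu)/2}$ centers. Most such pairs are unnecessary. Pairs with many intermediate centers can be routed through a few random hubs. Routes for the other pairs give rise to an $(\ell,N)$-system, which must be sparse.

\subsection{Organization}
Section~\ref{sec:prelim} collects notation and tools. Section~\ref{sec:buy} develops the buying procedures. Sections~\ref{sec:main}, \ref{sec:below} and~\ref{sec:lower} prove Theorems~\ref{thm:main}, \ref{thm:below} and~\ref{thm:lower}. Appendix~\ref{app:base} constructs the subgraph from which both upper bounds start.

\section{Preliminaries}\label{sec:prelim}

Logarithms are binary. Hidden constants are absolute unless we say otherwise. For the upper bounds we assume that $G$ is connected, since its components can be joined by cut edges that are discarded at the end. We write $\dist$ for $\dist_G$. For a vertex, vertex set or path $X$, let $\ball(X,R)$ be the set of vertices at distance at most $R$ from $X$ in $G$. The number of edges of a path $\pi$ is $|\pi|$, and $\pi[x,y]$ is its subpath from $x$ to $y$.

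By slightly perturbing the edge lengths, fix one \emph{canonical} shortest path between every two vertices. Subpaths of canonical paths are canonical, and two canonical paths intersect in a subpath or not at all. All distances refer to the unperturbed graph.

An \emph{$R$-packing} of $X\subseteq V$ is a maximal set $A\subseteq X$ with pairwise distances greater than $2R$. The balls $\ball(v,R)$, $v\in A$, are disjoint, and $X\subseteq\ball(A,2R)$.

\begin{lemma}[\cite{ADD}]\label{lem:mult}
For every integer $\kappa\ge1$, every $n$-vertex graph has a spanner with stretch $(2\kappa-1)d$ and $O(n^{1+1/\kappa})$ edges.
\end{lemma}

\begin{lemma}[\cite{BV}]\label{lem:preserver}
For any $p$ vertex pairs in an undirected unweighted $n$-vertex graph, some subgraph with $O(n^{2/3}p^{2/3}+np^{1/3})$ edges preserves their distances exactly.
\end{lemma}

\paragraph{The base graph.} Our spanners are obtained by adding edges to the following subgraph.

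\begin{lemma}\label{lem:base}
Let $k\ge2$ and $\mu=2^{k+3}$. There is an integer $t=t(k)$ with $\mu\le t\le2^{O(k)}$ such that, for every connected $G$ and every real $\Delta\ge n^{1/2^{k+2}}$, some $H_0\subseteq G$ with $O(n\Delta)$ edges has the following properties.
\begin{enumerate}[label=\textup{(B\arabic*)}]
\item $\dist_{H_0}(u,v)\le\mu$ for every edge $(u,v)$ of $G$.
\item $\dist_{H_0}(u,v)\le50\max\{\dist(u,v),t\}$ for all $u,v\in V$.
\item For every canonical path $\pi$ there is a set $F\subseteq E$ with $|F|\le|\ball(\pi,t)|/(2^{k+1}\Delta)$ such that $\dist_{H_0\cup F}(x,y)\le\dist(x,y)+t$ for all $x,y\in\pi$.
\end{enumerate}
\end{lemma}

The proof is in Appendix~\ref{app:base}. The work there serves only to make the constants independent of $k$. For constant $k$ one could simply take a multiplicative spanner together with all edges at vertices of degree at most $3\cdot2^{k+1}\Delta$. This satisfies the lemma with constants that depend on $k$, because a vertex has at most three neighbors on a shortest path.

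\paragraph{Systems of unique paths.} We need a few standard facts about $\theta_\ell$.

\begin{lemma}\label{lem:systems}
For fixed $\ell\ge2$, we have $1/N\le\theta_\ell(N)\le1$ and $\theta_\ell(N^2)\ge\theta_\ell(N)^2$. For large $N$, we have $2^{-O_\ell(\sqrt{\log N})}\le\theta_\ell(N)\le2^{-\Omega(\log^*N)}$.
\end{lemma}
\begin{proof}
The first bounds are immediate. For the product inequality, take ordered pairs of vertices in each layer, join two pairs if they are adjacent in both coordinates, and designate all pairs of designated paths. The asymptotic lower bound is the Behrend-type construction in \cite[Section~2]{ABP}.

For the upper bound, truncate the system to its first three layers and join the endpoints of each truncated designated path by an edge. The resulting graph has exactly $\theta_\ell(N)N^2\le N^2$ triangles, and they are edge-disjoint. Fox \cite{Fox} proved that an $m$-vertex graph that cannot be made triangle-free by deleting $\eps m^2$ edges has at least $m^3/T$ triangles, where $T$ is a tower of twos of height $O(\log(1/\eps))$. Applying this with $m=3N$ and $\eps=\theta_\ell(N)/10$ gives $T\ge N$, and the bound follows.
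\end{proof}

\section{Amortized Path Buying}\label{sec:buy}

Fix $k,\Delta,t,H_0$ as in Lemma~\ref{lem:base}, and put $c=208$. This section has two further parameters, an integer $r\ge5ck$ and a real $\lambda>0$. For $0\le j\le k$ define
\begin{equation}\label{eq:params}
R_j=t(4r)^j,\qquad \sigma_j=1+\frac{5cj}{r}\le2,\qquad \tau_j=2^{j+1}\lambda^{2^j-1}(2^k\Delta)^{2^j}.
\end{equation}
Thus $\tau_0=2^{k+1}\Delta$ and $\tau_{j+1}=2^{-j}\lambda\tau_j^2$. Our goal is the following lemma.

\begin{lemma}\label{lem:scale}
Each of the following can be achieved by a subgraph $H\subseteq G$ that consists of $H_0$ and at most $41\lambda n$ further edges.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Provided that $\tau_k\ge n/r$: for all $x,y\in V$, $\dist_H(x,y)\le\sigma_{k-1}\dist(x,y)+6cR_{k-1}$.
\item For all $x,y\in V$ with $\dist(x,y)=R_{k-1}/4$ and $|\ball(x,R_{k-1})|\le\tau_{k-1}$, we have $\dist_H(x,y)\le\sigma_{k-1}\dist(x,y)$.
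\end{enumerate}
\end{lemma}

\subsection{Potentials and two subroutines}

We maintain a graph $H$ that starts as $H_0$ and only gains edges. A pair $(u,v)$ is \emph{$j$-tight} if
\[
\dist_H(u,v)\le\sigma_j\dist(u,v)+cR_j .
\]
Let $V_j(z)=\ball(z,2rR_j)$ for $0\le j\le k-2$, and let $V_{k-1}(z)=V$. For $0\le j\le k-1$, put $\lambda_j=18\cdot2^{-j}\lambda$ and
\[
\Phi_j=\lambda_j\sum_{z\in V}\frac{|\{u\in V_j(z): (z,u)\text{ is not $j$-tight}\}|}{|V_j(z)|}.
\]
Each $\Phi_j$ is nonnegative and never increases, and $\sum_j\Phi_j\le36\lambda n$. (Budgets that decay geometrically with the level are also used in \cite{Pettie,HP}.) Amortized costs are measured by
\[
\Psi_j=|E(H)|+\sum_{i<j}\Phi_i\qquad(0\le j\le k).
\]

\begin{lemma}\label{lem:buy}
For $0\le j\le k-1$ there is a subroutine $\buy_j$ that, given a canonical path $\pi$, adds edges to $H$ so that all pairs of vertices in $\ball(\pi,R_j)$ become $j$-tight. It increases $\Psi_j$ by at most $|\ball(\pi,R_j)|/\tau_j$.
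\end{lemma}

\begin{lemma}\label{lem:connect}
For $0\le j\le k-1$ there is a subroutine $\connect_j$ whose input is a canonical $x$--$y$ path $\pi$ and a number $U$ such that
\begin{equation}\label{eq:valid}
\ball(\pi,R_j)\subseteq V_j(z)\quad\text{and}\quad|V_j(z)|\le U\qquad\text{for all }z\in\ball(\pi,R_j).
\end{equation}
It adds edges to $H$ so that $\dist_H(x,y)\le\sigma_j|\pi|+5cR_j$, and it increases $\Psi_{j+1}$ by at most $U/(9\tau_{j+1})$.
\end{lemma}

We prove the two lemmas together, in the order $\buy_0,\connect_0,\buy_1,\connect_1,\dots$.

The subroutine $\buy_0(\pi)$ adds the set $F$ from (B3), which has the required size. Given $u,v\in\ball(\pi,t)$, choose $x,y\in\pi$ within distance $t$ of $u$ and $v$ respectively. By (B2) and (B3),
\[
\dist_H(u,v)\le100t+\dist(x,y)+t\le\dist(u,v)+103t,
\]
so $(u,v)$ is $0$-tight.

\subsection{Step 1. From buying to connecting}

Assume that $\buy_j$ is available. Write $R=R_j$, $\pi=(x_0,\dots,x_d)$, $T=\ball(\pi,R)$ and $M=U/(\lambda_j\tau_j)$. Since $2M/\tau_j=U/(9\tau_{j+1})$, we may increase $\Psi_{j+1}=\Psi_j+\Phi_j$ by $2M/\tau_j$.

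If $|T|<2M$, we call $\buy_j(\pi)$ and are done. Otherwise let $a$ be the smallest index and $b$ the largest index such that
\[
X=\ball(\pi[x_0,x_a],R)\qquad\text{and}\qquad Y=\ball(\pi[x_b,x_d],R)
\]
have at least $M$ vertices each. Let $\pi'=(x_0,\dots,x_{a-1})$ and $\pi''=(x_{b+1},\dots,x_d)$; these may be empty. Both $\ball(\pi',R)$ and $\ball(\pi'',R)$ have fewer than $M$ vertices. They therefore do not cover $T$, so $a\le b$. Moreover, the set $Z=\ball(\pi[x_a,x_b],R)$ satisfies $|T|\le|Z|+2M$.

\paragraph{Case 1. There are $u\in X$, $z\in Z$, $v\in Y$ such that $(z,u)$ and $(z,v)$ are both $j$-tight.}
Call $\buy_j$ on $\pi'$ and on $\pi''$, skipping an empty path. This increases $\Psi_j$, and hence $\Psi_{j+1}$, by at most $2M/\tau_j$.

For the stretch, choose $p\le a\le m\le b$ with $u\in\ball(x_p,R)$ and $z\in\ball(x_m,R)$. Let $p'=\max\{p-1,0\}$. Either $p'=0$, or both $x_0$ and $x_{p'}$ lie on $\pi'$, so $(x_0,x_{p'})$ is $j$-tight. By (B2), $\dist_H(x_{p'},u)\le50(R+1)\le100R$. Going from $x_0$ through $x_{p'}$ and $u$ to $z$ gives
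\[
\dist_H(x_0,z)\le(\sigma_jp+cR)+100R+\big(\sigma_j(m-p+2R)+cR\big)\le\sigma_jm+\tfrac52cR,
\]
where we used $\sigma_j\le2$ and $104=c/2$. Symmetrically, $\dist_H(z,x_d)\le\sigma_j(d-m)+\frac52cR$. The sum is the required bound.

\paragraph{Case 2. There are no such vertices.}
Call $\buy_j(\pi)$, which in particular makes $(x_0,x_d)$ $j$-tight. Before the call, each $z\in Z$ was $j$-tight with no vertex of $X$, or with no vertex of $Y$. So it had at least $M$ non-tight partners in $T\subseteq V_j(z)$. After the call it has none in $T$. Hence $\Phi_j$ drops by at least $|Z|\lambda_jM/U=|Z|/\tau_j$, and $\Psi_{j+1}$ increases by at most $(|T|-|Z|)/\tau_j\le2M/\tau_j$.

This proves Lemma~\ref{lem:connect} for $j$.

\subsection{Step 2. From connecting to buying at the next level}

Let $j\le k-2$, assume that $\connect_j$ is available, and put $L=rR_j=R_{j+1}/4$.

\begin{claim}\label{clm:piece}
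If $\dist(x,y)=L$, then one call to $\connect_j$ achieves $\dist_H(x,y)\le\sigma_{j+1}L$ and increases $\Psi_{j+1}$ by at most $|\ball(x,R_{j+1})|/(9\tau_{j+1})$.
\end{claim}
\begin{proof}
Let $\alpha$ be the canonical $x$--$y$ path. Any two vertices of $\ball(\alpha,R_j)$ are at distance at most $L+2R_j\le2L$. So each $z\in\ball(\alpha,R_j)$ satisfies $\ball(\alpha,R_j)\subseteq V_j(z)=\ball(z,2L)\subseteq\ball(x,4L)$. Thus \eqref{eq:valid} holds with $U=|\ball(x,R_{j+1})|$. Finally, $\sigma_jL+5cR_j=\sigma_{j+1}L$.
\end{proof}

The subroutine $\buy_{j+1}(\pi)$ marks the vertices $y_0,y_1,\dots$ at positions $0,L,2L,\dots$ of $\pi$, and applies Claim~\ref{clm:piece} to each consecutive pair. As $\pi$ is a shortest path, $\dist(y_i,y_{i'})=|i-i'|L$. A vertex therefore lies in at most nine of the balls $\ball(y_i,4L)$. So $\Psi_{j+1}$ increases by at most $|\ball(\pi,R_{j+1})|/\tau_{j+1}$ in total.

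Any $u,v\in\ball(\pi,R_{j+1})$ are within distance $2R_{j+1}$ of marked vertices $y_i$ and $y_{i'}$ respectively. By (B2),
\[
\dist_H(u,v)\le200R_{j+1}+\sigma_{j+1}\dist(y_i,y_{i'})\le\sigma_{j+1}\dist(u,v)+208R_{j+1}.
\]
This proves Lemma~\ref{lem:buy} for $j+1$, and completes the induction.

\subsection{Size analysis}

\begin{proof}[Proof of Lemma~\ref{lem:scale}]
For (a), while some pair $x,y$ violates the bound, call $\connect_{k-1}$ on its canonical path with $U=n$. The call increases $\Psi_k$ by at most $n/(9\tau_k)\le r/9$. It decreases $\dist_H(x,y)$ by more than $cR_{k-1}\ge\mu r$. By (B1), one new edge decreases a distance by at most $\mu$, so the call adds at least $r$ edges. Hence the process ends, and if it adds $e$ edges in all, then $\Psi_k$ increases by at most $e/9$. On the other hand, $\Psi_k$ increases by at least $e-36\lambda n$. So $e\le41\lambda n$.

For (b), while some pair violates the bound, apply Claim~\ref{clm:piece} to it with $j=k-2$. Each call adds at least one edge and increases $\Psi_{k-1}$ by at most $1/9$. Again $e-36\lambda n\le e/9$.
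\end{proof}

\section{Spanners Matching the Emulator Bound}\label{sec:main}

We now prove Theorem~\ref{thm:main}. A \emph{scale} is a power of two $r\ge5ck$. It \emph{serves} the distances $d$ with $t(4r)^k\le d<t(8r)^k$.

\subsection{Algorithm description}

Take $H_0$ from Lemma~\ref{lem:base} with $\Delta=n^\nu$. For each scale $r$ that serves some distance of $G$, set
\[
\lambda=2^{-k}r^{-1/2^k}\Delta .
\]
By \eqref{eq:params}, $\tau_k\ge\lambda^{2^k-1}(2^k\Delta)^{2^k}\ge\Delta^{2^{k+1}-1}/r=n/r$, so Lemma~\ref{lem:scale}(a) applies. The spanner $H$ is the union of $H_0$ and the graphs obtained for these scales.

\subsection{Stretch analysis}

The stretch bound is the case $q=6c$ of the next claim, which we use again in Section~\ref{sec:below}.

\begin{claim}\label{clm:stretch}
Let $H\supseteq H_0$. Suppose that $\dist_H(x,y)\le(1+5ck/r)d+q\,t(4r)^{k-1}$ whenever a scale $r$ serves $d=\dist(x,y)$. Then $H$ has stretch $d+O((k+q)d^{1-1/k})+2^{O(k)}$.
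\end{claim}
\begin{proof}
Recall that $t^{1/k}=O(1)$. If $r$ serves $d$, then $4r\le(d/t)^{1/k}<8r$, and so
\[
d/r\le8t^{1/k}d^{1-1/k}\qquad\text{and}\qquad t(4r)^{k-1}\le t^{1/k}d^{1-1/k}.
\]
If no scale serves $d$, then $d<t(40ck)^k$, since the smallest scale is less than $10ck$. In that case $d=O(kd^{1-1/k})$, and (B2) gives $\dist_H(x,y)\le50d+50t=O(kd^{1-1/k})+2^{O(k)}$.
\end{proof}

\subsection{Size analysis}

All scales share $H_0$, which has $O(n\Delta)$ edges. The number of other edges is at most
\[
41\cdot2^{-k}n\Delta\sum_{i\ge0}2^{-i/2^k}\le41\cdot2^{-k}n\Delta\cdot2^{k+1}=82n\Delta .
\]
Hence $|E(H)|=O(n^{1+\nu})$, and Theorem~\ref{thm:main} follows.

\section{Spanners below the Emulator Bound}\label{sec:below}

In this section we prove Theorem~\ref{thm:below}. Constants in size bounds may now depend on $k$ and $\ell$. Constants in stretch bounds remain absolute.

\subsection{Linking few pairs of centers}

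Bounds of Ruzsa--Szemer\'edi type have been applied to distance preservers by Bodwin \cite{Bodwin}, and to hub labelings by Kosowski, Uzna\'nski, and Zuzic \cite{KUZ}. The next proof shares with the latter the split into pairs with many and with few intermediate vertices. Given a set $\lset$ of unordered pairs, call $u$ and $v$ \emph{linked} if $u=v$ or $\{u,v\}\in\lset$.

\begin{lemma}\label{lem:link}
Let $A\subseteq V$ with $|A|\le N$, let $D\ge1$ be an integer, and let $\theta=\theta_\ell(N)$. There is a set $\lset$ of $O(D^\ell\theta^{1/(2\ell)}N^2)$ pairs from $A$ with the following property. For all $w_0,\dots,w_\ell\in A$ with $\dist(w_{i-1},w_i)\le D$ for each $i$, either
\begin{enumerate}[label=\textup{(\roman*)}]
\item $w_{i-1}$ and $w_i$ are linked for some $i$; or
\item some $z\in A$ is linked to both $w_0$ and $w_\ell$, and $\dist(w_0,z)+\dist(z,w_\ell)\le\sum_{i=1}^\ell\dist(w_{i-1},w_i)$.
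\end{enumerate}
\end{lemma}
\begin{proof}
If two consecutive vertices coincide, then (i) holds. So it suffices to fix a vector $(d_1,\dots,d_\ell)\in\{1,\dots,D\}^\ell$ of consecutive distances and to handle it with $O(\theta^{1/(2\ell)}N^2)$ pairs.

Form a graph whose layers $0,\dots,\ell$ are copies of $A$. Join $u$ in layer $i-1$ to $v$ in layer $i$ if $\dist(u,v)=d_i$. A \emph{route} is an $\ell$-edge path from layer $0$ to layer $\ell$; the routes are exactly the sequences to be handled. Let $I(u,v)$ be the set of internal vertices of all routes from $u$ to $v$. Put $M=2\theta^{-1/\ell}\ge2$. Call $(u,v)$ \emph{rich} if $|I(u,v)|>M$, and \emph{poor} otherwise.

\emph{Rich pairs.} Make each vertex of $A$ a hub independently with probability $M^{-1/2}$, and link every hub to all of $A$. If $I(u,v)$ contains a copy of a hub $z$, then (ii) holds for all routes from $u$ to $v$, by the triangle inequality. If a rich pair $(u,v)$ has no such hub, link $u$ to $v$, so that (ii) holds with $z=u$. For a rich pair, $I(u,v)$ contains copies of more than $M/\ell$ vertices of $A$, so this happens with probability at most $e^{-\sqrt M/\ell}\le\ell/\sqrt M$. Some choice of hubs therefore uses at most $(\ell+1)N^2/\sqrt M=O(\theta^{1/(2\ell)}N^2)$ pairs.

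\emph{Poor pairs.} Let $\fset$ be a maximal family of edge-disjoint routes whose endpoints form poor pairs. Link the two ends of every edge of every route in $\fset$. By maximality, (i) now holds for every route between a poor pair.

To bound $|\fset|$, select each vertex of layers $1,\dots,\ell-1$ independently with probability $1/M$. Keep a route of $\fset$ from $u$ to $v$ if the selected vertices of $I(u,v)$ are exactly its own internal vertices. This has probability at least $M^{-(\ell-1)}(1-1/M)^M\ge M^{-(\ell-1)}/4$. In the union of the kept routes all internal vertices are selected, so each kept route is the only route there between its endpoints. After padding the layers with isolated vertices, this union is an $(\ell,N)$-system. Taking expectations, $|\fset|\le4M^{\ell-1}\theta N^2=O(\theta^{1/\ell}N^2)$.
\end{proof}

\subsection{Algorithm description}

Let $\rho=\rho_\ell(n)\in[1/n,1]$, and set
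\[
b=3k2^k(\ell+1)+2^{k+1},\qquad \eta=\rho^{1/(4\ell(b+1))},\qquad \Delta=\eta n^\nu,\qquad r_0=\eta^{-3\cdot2^k}.
\]
Since $\eta\ge n^{-\nu/2}$, we have $\Delta\ge n^{1/2^{k+2}}$. Take $H_0$ from Lemma~\ref{lem:base}. The spanner $H$ consists of $H_0$ and the following edges, for each scale $r$ that serves some distance of $G$.

\paragraph{Handling large scales.} If $r>r_0$, apply Lemma~\ref{lem:scale}(a) with $\lambda=\eta^{-2}r^{-1/2^k}n^\nu$. This is allowed because $\tau_k\ge\lambda^{2^k-1}\Delta^{2^k}\ge\eta^{2-2^k}n/r\ge n/r$.

\paragraph{Handling small scales.} If $r\le r_0$, apply Lemma~\ref{lem:scale}(b) with $\lambda=\Delta$. Write $R=R_{k-1}$. Call a vertex $v$ \emph{heavy} if $|\ball(v,R)|>\tau_{k-1}$, and let $A$ be an $R$-packing of the heavy vertices. As $\tau_{k-1}\ge\Delta^{2^k-1}$, we have $|A|\le N:=\lceil n/\Delta^{2^k-1}\rceil$. Apply Lemma~\ref{lem:link} to $A$ with $D=t(8r)^k+4R$. Add a shortest path for every linked pair at distance at most $\ell D$.

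\subsection{Stretch analysis}

We verify the hypothesis of Claim~\ref{clm:stretch} with $q=O(\ell)$. For large scales it follows from Lemma~\ref{lem:scale}(a). So let a small scale $r$ serve $\dist(x,y)$, and let $\pi$ be a shortest $x$--$y$ path. Define the \emph{excess} of two vertices $u,v$ of $\pi$ as $\dist_H(u,v)-\sigma_{k-1}\dist(u,v)$. It is subadditive along $\pi$, and we must show that $(x,y)$ has excess $O(\ell R)$.

Mark the vertices at positions $0,R/4,2R/4,\dots$ of $\pi$. They cut $\pi$ into pieces. By Lemma~\ref{lem:scale}(b), a piece of length $R/4$ whose first vertex is not heavy has excess at most $0$. By (B2), every piece has excess $O(R)$. If no marked vertex is heavy, we are done. Otherwise let $z_1,\dots,z_m$ be the heavy marked vertices, in order. The pairs $(x,z_1)$, $(z_i,z_{i+1})$ and $(z_m,y)$ all have excess $O(R)$. It remains to bound the excess of $(z_1,z_m)$.

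Choose $w_i\in A$ within distance $2R$ of $z_i$. Then $\dist(w_i,w_j)\le\dist(z_i,z_j)+4R\le D$ for all $i,j$. If $w_i$ and $w_j$ are linked, then $H$ contains a shortest path between them, so $(z_i,z_j)$ has excess $O(R)$ by (B2).

Let $i_0=1$. For $s=0,\dots,\ell-1$, let $j\ge i_s$ be the largest index such that $w_j$ is linked to $w_{i_s}$, and put $i_{s+1}=\min\{j+1,m\}$. Each pair $(z_{i_s},z_{i_{s+1}})$ has excess $O(R)$. If $i_\ell=m$, we are done.

Otherwise, for each $s<\ell$, the vertex $w_{i_s}$ is linked to no $w_j$ with $j\ge i_{s+1}$. So alternative (i) of Lemma~\ref{lem:link} fails for the sequence $w_{i_0},\dots,w_{i_{\ell-1}},w_m$. Alternative (ii) gives a vertex $z$ linked to both $w_1$ and $w_m$, with
\[
\dist(w_1,z)+\dist(z,w_m)\le\min\{\ell D,\ \dist(z_1,z_m)+4\ell R\}.
\]
Both distances on the left are preserved in $H$. By (B2), $(z_1,z_m)$ has excess $O(\ell R)$.

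\subsection{Size analysis}

The graph $H_0$ has $O(\eta n^{1+\nu})$ edges. The sizes at the large scales form a geometric series, with sum $O(\eta^{-2}r_0^{-1/2^k}n^{1+\nu})=O(\eta n^{1+\nu})$.

At a small scale, Lemma~\ref{lem:scale}(b) adds $O(\eta n^{1+\nu})$ edges. Since $n/\Delta^{2^k-1}=\eta^{1-2^k}n^{(1+\nu)/2}$, we have
\[
n\le N^2\le4\eta^{-2^{k+1}}n^{1+\nu}.
\]
Lemma~\ref{lem:systems} then gives $\theta_\ell(N)\le\theta_\ell(N^2)^{1/2}\le\rho^{1/2}$. Also $D=O(r_0^k)$. The paths between linked pairs therefore have
\[
O\big(D^{\ell+1}\rho^{1/(4\ell)}N^2\big)=O\big(\eta^{-b}\rho^{1/(4\ell)}n^{1+\nu}\big)=O(\eta n^{1+\nu})
\]
edges in total. There are $O(\log(1/\eta))$ small scales, so $|E(H)|=O(\sqrt\eta\,n^{1+\nu})$. This proves Theorem~\ref{thm:below} with $a=1/(8\ell(b+1))$. Its last assertion is the case $\ell=2$, together with Lemma~\ref{lem:systems}.

\section{A Converse to the Saving}\label{sec:lower}

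We prove Theorem~\ref{thm:lower}. The construction is that of Abboud, Bodwin, and Pettie \cite{ABP}. The only changes are that we start from an arbitrary system, and that we assign ports independently in different copies. Constants may depend on $k$ and $\ell$. Fix $N$, and write $\theta=\theta_\ell(N)$, $N_j=N^{2^j}$ and $e_j=(2\ell-1)^j$.

\begin{lemma}\label{lem:hard}
For $0\le j\le k$ there is a layered graph $G_j$ with $O(N^{2^{j+1}-1})$ vertices and layers $0,\dots,d_j$, where $d_j\le(j+1)(2\ell)^{j+1}$, with the following properties. Its first layer (the \emph{inputs}) and its last layer (the \emph{outputs}) have $N_j$ vertices each. There is a set $\pset_j$ of at least $\theta^{O(1)}N_j^2$ input--output pairs at distance $d_j$. There are pairwise disjoint edge sets $E_j(p)$, $p\in\pset_j$, such that deleting $E_j(p)$ increases the distance of $p$ by at least $e_j$.
\end{lemma}
\begin{proof}
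Let $G_0=K_{N,N}$, with all $N^2$ pairs, each owning its edge.

Given $G_j$, use Lemma~\ref{lem:systems} to take an $(\ell,N_j)$-system with at least $\theta^{2^j}N_j^2$ designated paths. Form an \emph{outer graph} with layers $0,\dots,2\ell$. Its layer $i$ consists of the $N_{j+1}$ pairs $(u,v)$ with $u$ in layer $\lceil i/2\rceil$ and $v$ in layer $\lfloor i/2\rfloor$ of the system. Its edges alternately advance $u$ and $v$ along an edge of the system. Each ordered pair of designated paths gives a designated outer path. That path is the only $2\ell$-edge path between its endpoints, and any two of its consecutive edges determine it. Each outer vertex has at most $N_j$ incoming and at most $N_j$ outgoing edges.

Replace each vertex of layers $1,\dots,2\ell-1$ by a copy of $G_j$. Attach its incoming edges to inputs, and its outgoing edges to outputs, by independent uniformly random injections. Subdivide each outer edge into a path of length $e_{j+1}$. The result is a layered graph $G_{j+1}$ with $d_{j+1}=(2\ell-1)d_j+2\ell e_{j+1}$ and with $O(N_{j+1}(N^{2^{j+1}-1}+N_j))$ vertices. Both bounds are as required.

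A designated outer path \emph{survives} if it enters and leaves each of its $2\ell-1$ copies through a pair of $\pset_j$. This has probability $(|\pset_j|/N_j^2)^{2\ell-1}$. Fix injections for which at least $\theta^{O(1)}N_{j+1}^2$ paths survive, and let $\pset_{j+1}$ consist of their endpoint pairs. For $p\in\pset_{j+1}$, let $E_{j+1}(p)$ be the union of the edge sets owned by the $2\ell-1$ pairs that its path uses. These unions are disjoint, since a pair in a copy determines two consecutive outer edges.

Consider a simple path that joins $p$ and avoids $E_{j+1}(p)$. If it traverses a subdivided edge backwards, its length is at least $d_{j+1}+2e_{j+1}$. Otherwise it follows the designated outer path and loses at least $e_j$ in each copy, hence at least $e_{j+1}$ in total.
\end{proof}

We have $e_k\ge\ell^k$ and $d_k^{1-1/k}\le(k+1)(2\ell)^{k-1/k}$. So we can choose $\ell$, depending only on $k$ and $C$, such that $e_k>Cd_k^{1-1/k}$. Every spanner of $G_k$ with stretch $d+Cd^{1-1/k}$ then meets each set $E_k(p)$. With $n=|V(G_k)|$, it has at least $\theta^{O(1)}N^{2^{k+1}}=\Omega(\theta^{O(1)}n^{1+\nu})$ edges.

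Finally, $\theta_\ell(N)$ is positive and tends to $0$, so infinitely many $N$ satisfy $\theta_\ell(N)=\rho_\ell(N)$. For these $N$ we have $\theta\ge\rho_\ell(n)$, as $n\ge N$. Theorem~\ref{thm:lower} follows.

\appendix
\section{Proof of Lemma~\ref{lem:base}}\label{app:base}

All hidden constants in this appendix are absolute. Recall that $\mu=2^{k+3}$, and set
\[
K=\mu^2,\qquad h=K^{43},\qquad W=Kh\Delta,\qquad g=2h\mu,\qquad t=3g\cdot20^{k+2}=2^{O(k)}.
\]
A vertex $v$ is \emph{thin} if $|\ball(v,3h)|\le W$, and \emph{thick} otherwise. A path is thin if all its vertices are. We start $H_0$ with the spanner of Lemma~\ref{lem:mult} for $\kappa=2^{k+2}$. It has $O(n\Delta)$ edges and gives (B1).

\subsection{Handling thin paths}

As in \cite{BV,TanZhang}, regions of small volume are handled by exact distance preservers.

\begin{claim}\label{clm:thin}
We can add $O(n\Delta)$ edges to $H_0$ so that the endpoints of every thin canonical path are joined by a shortest path of $G$ with at most $2h$ edges outside $H_0$.
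\end{claim}
\begin{proof}
Put each thin vertex into a set $S$ independently with probability $q=K/h$. Define:
\begin{itemize}
\item $\Pi$, the set of canonical paths of length between $1$ and $h$ with both endpoints in $S$;
\item $\Pi^*$, the set of thin canonical paths of length exactly $h$ with no internal vertex in $S$;
\item $J$, the number of pairs of distinct paths of $\Pi$ that share a vertex.
\end{itemize}
Two such intersecting paths have three or four distinct endpoints, all within distance $2h$ of each other. Using $Wq=K^2\Delta\ge1$, we get
\begin{gather*}
\mathbb E|\Pi|\le nWq^2=nK^3\Delta/h,\qquad \mathbb EJ=O(nq(Wq)^3)=O(nK^7\Delta^3/h),\\
h\cdot\mathbb E|\Pi^*|\le hnW(1-q)^{h-1}\le n\Delta K^{87}e^{-K/2}=O(n\Delta).
\end{gather*}
By Markov's inequality, we can fix $S$ so that all three quantities are at most four times these bounds.

Add to $H_0$ the paths of $\Pi^*$, and a subgraph that preserves the distance between the endpoints of each path in $\Pi$. To see that this suffices, cut a thin canonical path at its vertices in $S$. A piece of length at least $h$ is a union of paths of $\Pi^*$. A shorter piece with both ends in $S$ has a replacement of equal length in $H_0$. At most two pieces remain, each shorter than $h$. We now show that $O(n\Delta)$ edges suffice for the preserver.

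\emph{Case 1: $\Delta\le K^{12}$.} Here $J=O(n)$. We take the union of $\Pi$ and count intersections, in the manner of \cite{CE}. Insert the paths one at a time. If a path meets $i$ earlier paths, then its intersection with their union has at most $i$ components. So its number of new edges exceeds its number of new vertices by at most $i$. The union thus has at most $n+J=O(n)$ edges.

\emph{Case 2: $\Delta>K^{12}$.} Take all edges at vertices of degree at most $\Delta$. Then take each path of $\Pi$ that has fewer than $h/K^3$ vertices of larger degree. This costs at most $n\Delta+|\Pi|h/K^3=O(n\Delta)$ edges.

Each remaining path $\pi\in\Pi$ has $|\ball(\pi,1)|\ge\Delta h/(3K^3)$, since a vertex has at most three neighbors on $\pi$. Choose a maximal family of remaining paths whose sets $\ball(\pi,1)$ are disjoint. It has at most $b=3nK^3/(\Delta h)$ members. Pick one endpoint $z$ of each member. Every remaining path comes within distance $2$ of a member, and so lies inside one of the balls $\ball(z,3h)$; assign it to such a ball. These balls have at most $W$ vertices each, and they receive $O(b\Delta^2)$ paths in total. Apply Lemma~\ref{lem:preserver} in each induced subgraph $G[\ball(z,3h)]$ to the endpoints of its paths. By H\"older's inequality and $bW=3nK^4$, the total number of edges is
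\[
O\big(bW^{2/3}\Delta^{4/3}+bW\Delta^{2/3}\big)=O\left(n\Delta\cdot\frac{K^4}{(Kh)^{1/3}}+n\Delta\cdot\frac{K^4}{\Delta^{1/3}}\right)=O(n\Delta).\qedhere
\]
\end{proof}

Combining the claim with (B1) gives
\begin{equation}\label{eq:thin}
\dist_{H_0}(x,y)\le\dist(x,y)+g\qquad\text{whenever the canonical $x$--$y$ path is thin.}
\end{equation}

\subsection{Property (B3)}

Let $Q$ be a $3h$-packing of the thick vertices of $\pi$, so that $|Q|\le|\ball(\pi,3h)|/W$. If $Q$ is empty, take $F=\emptyset$ and use \eqref{eq:thin}.

Otherwise put into $F$ every edge of $\pi$ with an endpoint in $\ball(Q,6h)$. There are at most $(12h+2)|Q|$ such edges. The other edges of $\pi$ form at most $|Q|+1\le2|Q|$ subpaths, and all of these are thin. For each of them, put into $F$ the at most $2h$ missing edges from Claim~\ref{clm:thin}. Then
\[
|F|\le18h|Q|\le\frac{18|\ball(\pi,3h)|}{K\Delta}\le\frac{|\ball(\pi,t)|}{2^{k+1}\Delta}.
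\]
Any $\pi[x,y]$ consists of edges of $F$, some of these thin subpaths in full, and at most two parts of such subpaths. Only the parts cause any error in $H_0\cup F$. By \eqref{eq:thin}, the total error is at most $2g\le t$.

\subsection{Property (B2)}

Spanners with constant multiplicative stretch and a small additive term appear in \cite{Pettie,BP,EGN}, and the jumping argument below follows that line of work. We give a proof because we need size $O(n\Delta)$ with an absolute constant. The next claim avoids paying for one shortest-path forest per level.

\begin{claim}\label{clm:forest}
Given at most $k+3$ nonempty vertex sets, we can add $O(n)$ edges to $H_0$ so that $\dist_{H_0}(v,A)\le2\dist(v,A)+3g$ for each given set $A$ and each $v\in V$.
\end{claim}
\begin{proof}
If there are no thick vertices, \eqref{eq:thin} suffices. Otherwise let $Z$ be a $3h$-packing of the thick vertices, so $|Z|\le n/(Kh)$. Add a shortest-path forest rooted at $Z$. For each $z\in Z$ and each $A$, add the first $4g$ edges of a shortest path from $z$ to $A$, or the whole path if it is shorter. This costs at most $n+(k+3)\cdot4gn/(Kh)\le9n$ edges.

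We prove the bound by induction on $d=\dist(v,A)$. Consider the canonical path from $v$ to a nearest vertex of $A$. If it is thin, use \eqref{eq:thin}. Otherwise let $u$ be the vertex just before its first thick vertex, or $u=v$ if $v$ is thick. Put $i=\dist(v,u)$, so that $\dist_{H_0}(v,u)\le i+g$. The forest leads from $u$ to some $z\in Z$ in at most $6h+1\le g$ steps, and $\dist(z,A)\le d-i+g$.

If $\dist(z,A)\le4g$, we reach $A$ with total length at most $d+3g$. Otherwise we reach a vertex $v'$ with $\dist_{H_0}(v,v')\le i+6g$ and $\dist(v',A)\le d-i-3g$. By induction,
\[
\dist_{H_0}(v,A)\le i+6g+2(d-i-3g)+3g\le2d+3g.\qedhere
\]
\end{proof}

If $n<3g$, then (B2) holds because $H_0$ is connected. So assume $n\ge3g$. Put $s_j=3g\cdot20^j$ and $m_j=2^js_j\Delta^{2^j-1}$. Call $v$ \emph{$j$-dense} if $|\ball(v,s_j)|\ge m_j$. Every vertex is $0$-dense, as $G$ is connected. No vertex is $(k+3)$-dense, as $m_{k+3}>n$. For $0\le j\le k+2$, let $A_j$ be an $s_j$-packing of the $j$-dense vertices, so $|A_j|\le n/m_j$.

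Apply Claim~\ref{clm:forest} to the nonempty sets $A_j$. Also, for each $a\in A_j$ with $|A_j\cap\ball(a,13s_j)|\le m_{j+1}/m_j$, add shortest paths from $a$ to all vertices of $A_j\cap\ball(a,13s_j)$. At level $j$ this costs at most $13s_jn\,m_{j+1}/m_j^2=520\cdot2^{-j}n\Delta$ edges. So the final graph $H_0$ has $O(n\Delta)$ edges.

Let $x\in V$, and let $j\le k+2$ be largest such that $x$ is $j$-dense. We show that $\dist_{H_0}(x,y)\le25s_j$ for every $y\in\ball(x,s_j)$. We have $\dist(x,A_j)\le2s_j$ and $\dist(y,A_j)\le3s_j$. By Claim~\ref{clm:forest}, there are $a,a'\in A_j$ with $\dist_{H_0}(x,a)\le5s_j$ and $\dist_{H_0}(y,a')\le7s_j$. Hence $\dist(a,a')\le13s_j$. The balls of radius $s_j$ around the vertices of $A_j\cap\ball(a,13s_j)$ are disjoint and have at least $m_j$ vertices each. They lie in $\ball(x,19s_j)\subseteq\ball(x,s_{j+1})$, which has fewer than $m_{j+1}$ vertices. So a shortest $a$--$a'$ path was added, and $\dist_{H_0}(x,y)\le25s_j$.

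Finally, walk along a shortest $u$--$v$ path by such jumps. Each jump other than the last advances by some $s_j$ at cost at most $25s_j$. The last costs at most $25s_{k+2}=25t$. Thus $\dist_{H_0}(u,v)\le25\dist(u,v)+25t$, which gives (B2).

\end{document}
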